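\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm,indentfirst}
\usepackage{geometry}
\def\Z{\mathbb{Z}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cT{\mathcal{T}}
\def\ab{\mathrm{ab}}

\begin{document}

\begin{center}
{\Large
Rota---Baxter envelopes and products of two groups\\
with the maximal and the minimal condition}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Every countable group is embedded into a simple group $G=AB$, where $A$ and $B$
are two-generated groups all of whose proper subgroups are finite cyclic.
Two old questions on factorized groups are thereby answered:
a product of two Noetherian groups need not be Noetherian,
and a product of two Artinian groups need not be Artinian.
\end{abstract}

\section*{Introduction}

A group $G$ is the product of its subgroups $A$ and $B$ if
$G=AB=\{ab\mid a\in A,\ b\in B\}$. The factorization is called exact if $A\cap B=1$.
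The basic question about such groups is which properties of the factors pass to $G$,
see the monograph \cite{AFG}.

In 1955, N. It\^{o} \cite{Ito} proved that a product of two abelian groups is metabelian.
By the theorem of O. Kegel and H. Wielandt (see \cite{AFG}), a finite product of
two nilpotent groups is solvable. In 2026, B. Li, T. Nasybullov, and L. Gong \cite{LNG}
showed that this fails for infinite groups. Their example is a direct product of finite 2-groups.

A group is Noetherian (Artinian) if it satisfies the maximal (minimal) condition on subgroups.
N.F. Sesekin proved that both conditions pass from abelian factors to their product, see \cite{AFG}.
A solvable product of two Artinian groups is Artinian \cite{Amberg,AFG}.
In 1980--1981, J. Lennox and J. Roseblade \cite{LR} and D.I. Zaitsev \cite{Zaitsev}
proved that a solvable product of two Noetherian groups is Noetherian.
In 1984, N.M. Suchkov \cite{Suchkov} found a nonperiodic product of two locally finite groups,
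but his factors satisfy neither chain condition.
To our knowledge, the following two problems have been open since the 1970s
(see \cite{Amberg,AFG}).

\textbf{Problem 1}.
Is every product of two Noetherian groups Noetherian?

\textbf{Problem 2}.
Is every product of two Artinian groups Artinian?

We answer both in the negative by a single construction.
For distinct odd primes $p,q$, we find a two-generated $p$-group $A$ and a two-generated $q$-group $B$
whose proper subgroups are finite cyclic and such that
{\it every countable group embeds into a simple group of the form $AB$} (Corollary 1).
This follows from a general theorem: any two countable groups without mixed identities
are the factors of an exact factorization that contains a given countable group (Theorem 4).
Our factors are not virtually solvable, and we claim nothing
about products of polycyclic or Chernikov groups.

The approach comes from Rota---Baxter operators (RB-operators, for short).
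In 2021, L. Guo, H. Lang, and Y. Sheng \cite{GLS} defined them on groups and observed that
each exact factorization gives one. V.G. Bardakov and V. Gubarev \cite{BG} related them to skew braces.
In 2017, V. Gubarev \cite{Gub} constructed the universal enveloping RB-algebras of
pre- and postassociative algebras. There, the missing values of the operator are adjoined
level by level as new letters, and a normal form shows which relations are forced.
We apply this idea to a pair of subgroups $A,B\le G$, which defines an RB-operator only on the subset $AB$.
For $x\notin AB$, we adjoin a letter $a$ to $A$ and the element $a^{-1}x$ to $B$.
If the letters are kept, one obtains the universal envelope, whose factors contain free groups.
The new step is to substitute generic elements of $A$ and $B$ for $a$ and $a^{-1}x$ at once.
This substitution turns out to be a Dehn filling in the sense of D. Osin \cite{OsinFill}
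and D. Groves and J. Manning \cite{GM}, and so it leaves the factors intact.

Two more ideas are borrowed. Free completion under a malnormality condition was used by
E. Rips, Y. Segev, and K. Tent \cite{RST} to construct sharply 2-transitive groups.
Infinite groups whose proper subgroups are finite, obtained as limits of hyperbolic groups,
are due to A.Yu. Olshanskii \cite{Olsh}. We follow his scheme in \S3,
with the extra requirement that the limit has no mixed identities.

In \S1, we collect the known results that are used and prove a statement on subgroups of prime order.
Products with prescribed factors are constructed in \S2.
In \S3, we construct the factors and solve Problems 1 and 2.

\section{Preliminaries}

All groups are countable, and all families of subgroups are finite.

\subsection{RB-operator on a group}

A map $R\colon G\to G$ is an RB-operator on a group $G$ \cite{GLS} if
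$$
R(g)R(h)=R\big(gR(g)hR(g)^{-1}\big),\quad g,h\in G.
$$
In this case $g\circ h=gR(g)hR(g)^{-1}$ is a second group operation on $G$ \cite{GLS},
and $(G,\cdot,\circ)$ is a skew brace \cite{BG}.

{\bf Example 1} \cite{GLS,BG}.
If $G=AB$ is exact, then $R(ab)=b^{-1}$ is an RB-operator, called splitting.
Here $(ab)\circ h=ahb$, so $(G,\circ)\cong A\times B$.

\subsection{Groups without mixed identities}

For $w\in A*\langle t\rangle$, where $\langle t\rangle\cong\Z$, and $a\in A$, let $w(a)$ be the image of $w$
under the retraction $A*\langle t\rangle\to A$, $t\mapsto a$.
We call $A$ a {\it MIF group} if for each finite set $W\subset A*\langle t\rangle$ of nontrivial elements
there is $a\in A$ with $w(a)\ne1$ for all $w\in W$.
This is equivalent to the absence of nontrivial mixed identities in $A$ \cite[\S5]{HO}.
A MIF group is infinite, since a finite group $A$ satisfies $t^{|A|}=1$.

\subsection{Relatively hyperbolic groups}

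Given a family $\cP=(P_1,\ldots,P_r)$ of subgroups of $G$, denote by $G/\cP$
the disjoint union of the $G$-sets $G/P_i$. The family is {\it malnormal}
({\it almost malnormal}) if any two distinct points of $G/\cP$ have trivial (finite) common stabilizer.

Relative hyperbolicity is understood as in \cite{OsinMem}, so finite generation is not assumed.
We use the following standard facts \cite{OsinMem}.

H1) A free product $P_1*\ldots*P_r$ is hyperbolic relative to its factors.
If $G$ is hyperbolic relative to $\cP$, then so is $G*\Z$.

H2) If $G$ is hyperbolic relative to $\cP$, then $\cP$ is almost malnormal.

H3) A group that is hyperbolic relative to hyperbolic subgroups is hyperbolic.

Let $G$ be hyperbolic relative to $\cP$ and generated by $X\cup P_1\cup\ldots\cup P_r$ with $X$ finite.
We need only one sufficient condition for a subgroup $Q$ to be relatively quasiconvex:
in the Cayley graph for this generating set, every geodesic with both ends in $Q$
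has all its vertices in $Q$. Relative quasiconvexity does not depend on $X$ \cite{Hruska}.

{\bf Theorem 1}.
a) \cite[Theorem 1.1]{Yang}
Let $G$ be hyperbolic relative to $(P_1,\ldots,P_r)$, and let $\cQ=(Q_1,\ldots,Q_r)$ be
an almost malnormal family of relatively quasiconvex subgroups with $P_i\le Q_i$.
Then $G$ is hyperbolic relative to $\cQ$.

b) \cite[Theorem 7.11]{Bowditch}
A hyperbolic group is hyperbolic relative to any almost malnormal family of infinite quasiconvex subgroups.

Next comes the Dehn filling theorem. Parts a) and b) are \cite[Theorem 1.1]{OsinFill},
and part c) is the Cohen---Lyndon property \cite{Sun}.

{\bf Theorem 2} \cite{OsinFill,Sun}.
Let $\Gamma$ be hyperbolic relative to $(Q_1,\ldots,Q_r)$, and let $S\subset\Gamma$ be finite.
There is a finite set $\Phi\subset\Gamma\setminus\{1\}$ with the following property.
Suppose that $N_i\trianglelefteq Q_i$ and $N_i\cap\Phi=\emptyset$ for all $i$, and let
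$K$ be the normal closure of $N_1\cup\ldots\cup N_r$ in $\Gamma$. Then

a) $K\cap Q_i=N_i$, and $\bar\Gamma=\Gamma/K$ is hyperbolic relative to the subgroups $\bar Q_i=Q_i/N_i$;

b) the map $\Gamma\to\bar\Gamma$ is injective on $S$;

c) $K$ is the free product of the subgroups $tN_it^{-1}$, where $1\le i\le r$ and
$t$ runs over a suitable left transversal of $Q_iK$ in $\Gamma$.

Write $K^{\ab}=K/[K,K]$. Part c) gives an isomorphism of $\bar\Gamma$-modules
\begin{equation}\label{eq:relmod}
K^{\ab}\cong\bigoplus_{i=1}^r \Z\bar\Gamma\otimes_{\Z\bar Q_i}N_i^{\ab}.
\end{equation}

A subgroup of a hyperbolic group is called elementary if it is virtually cyclic.
An element of infinite order lies in a unique maximal elementary subgroup,
which is quasiconvex and almost malnormal.

{\bf Theorem 3}. Let $G$ be a nonelementary hyperbolic group without nontrivial finite normal subgroups.

a) \cite{HO} $G$ is a MIF group. In particular, so is the free group of rank 2.

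b) \cite{MS} Let $H\le G$ be a finitely generated nonelementary subgroup that normalizes no
nontrivial finite subgroup of $G$. For each $k$, the group $H$ contains a free subgroup of rank $k$
that is quasiconvex and malnormal in $G$.

In \cite{MS}, the subgroup in b) is generated by $k$ independent random walks.
One takes a finitely supported symmetric measure whose support generates $H$.

\subsection{Subgroups of prime order}

Let $K\trianglelefteq\Gamma$ and $F\le\Gamma/K$. A {\it lift} of $F$ is a subgroup of $\Gamma$
that maps isomorphically onto $F$. The next statement is a variant of J.-P. Serre's
cohomological argument about finite subgroups, see \cite{Hueb}.

{\bf Statement}.
Let $K$ be a free normal subgroup of $\Gamma$, and suppose that $K^{\ab}$ has a $\Z$-basis $\Omega$
permuted by $\bar\Gamma=\Gamma/K$. Let $F\le\bar\Gamma$ have prime order $\ell$.

a) Any two lifts of $F$ are conjugate by an element of $K$. If $F_0$ is a lift,
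then the normalizer $N_{\bar\Gamma}(F)$ is the image of $N_\Gamma(F_0)$.

b) If $F$ has no lift, then $F$ fixes exactly one element of $\Omega$.

{\sc Proof}.
The preimage $E$ of $F$ has the free normal subgroup $K$ of index $\ell$.
By the theorem of J. Dyer and G.P. Scott \cite{DS}, every such group is a free product of a free group and
groups $C_j\times H_j$, $j\in J$, where $|C_j|=\ell$ and $H_j$ is free.
So the integral homology group $H_3(E)$ is a direct sum of $|J|$ copies of $\Z/\ell$.
The lifts of $F$ are exactly the conjugates of the groups $C_j$ in $E$.

As $K$ is free, the Lyndon---Hochschild---Serre spectral sequence has two rows
and gives an exact sequence
$$
H_2(F,K^{\ab})\to H_3(E)\to H_3(F)\to H_1(F,K^{\ab})\to H_2(E).
$$
The $F$-module $K^{\ab}$ is the direct sum of a free module and of one trivial module $\Z$
for each fixed point of $F$ in $\Omega$. Hence $H_2(F,K^{\ab})=0$, and $H_1(F,K^{\ab})$ has one
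summand $\Z/\ell$ for each fixed point. Since $H_3(F)=\Z/\ell$, we get $|J|\le1$.

If $F_0$ is a lift, then all lifts are conjugate to $F_0$ in $E=KF_0$, and therefore under $K$.
If the image of $\gamma\in\Gamma$ normalizes $F$, then $\gamma F_0\gamma^{-1}$ is again a lift,
so $\gamma\in KN_\Gamma(F_0)$. This proves a).
If there is no lift, then $E$ is free and $H_2(E)=H_3(E)=0$.
Thus $H_1(F,K^{\ab})\cong\Z/\ell$, which proves b).

\section{Products with prescribed factors}

In this section, we complete a partial factorization without changing its factors.

{\bf Theorem 4}.
Let $A_1,\ldots,A_m$, $m\ge2$, be countable MIF groups, and let $H$ be a countable group.
There is a group $G$ containing $A_1,\ldots,A_m$ and $H$ such that the family $(A_1,\ldots,A_m)$
is malnormal and $G=A_iA_j$ for all $i\ne j$. In particular, all these factorizations are exact.

Some malnormality is unavoidable. Suppose that $g\in A$ and $x^{-1}gx\in B$.
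If $x=ab$ in an exact factorization extending $(A,B)$, then $a^{-1}ga$ lies in both factors, and so $g=1$.
This forced relation, which does not involve the new letters, plays the role of the relation
$(a\prec b)c=a(b\succ c)$ in \cite{Gub}.

{\sc Definition}.
A pair $(G,\cP)$ is {\it good} if $\cP=(P_1,\ldots,P_r)$, $r\ge2$, is a malnormal family
of infinite subgroups and $G$ is hyperbolic relative to $\cP$.

Given a malnormal family $\cP$ in $G$ and an element $x\in G\setminus P_1P_2$, we adjoin a letter $a$ and put
\begin{equation}\label{eq:letter}
\begin{gathered}
b=a^{-1}x,\qquad \Gamma=G*\langle a\rangle=G*\langle b\rangle,\\
Q_1=P_1*\langle a\rangle,\qquad Q_2=P_2*\langle b\rangle,\qquad Q_i=P_i\quad(i\ge3).
\end{gathered}
\end{equation}
Then $x=ab\in Q_1Q_2$ and $Q_i\cap G=P_i$ for all $i$. Let $\cQ=(Q_1,\ldots,Q_r)$.

{\bf Lemma 1}.
The family $\cQ$ is malnormal in $\Gamma$.

{\sc Proof}.
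Normal forms in $\Gamma$ are described by the Bass---Serre tree $\cT$.
Its vertices are the cosets $\gamma G$. Let $v$ be the vertex $G$, and let $e$ be the oriented edge from $v$ to $av$.
The group $\Gamma$ preserves the orientation and acts freely and transitively on the edges $\gamma e$.

The edge $x^{-1}e$ goes from $v$ to $b^{-1}v$. Define
$$
\cT_1=Q_1e,\qquad \cT_2=Q_2x^{-1}e,\qquad \cT_i=\{v\}\quad (i\ge3),
$$
where edges are taken with their ends. By the choice of generators of $Q_i$, each $\cT_i$ is connected.
So it is a $Q_i$-invariant subtree with vertex set $Q_iv$.
For a point $c=\gamma Q_i$ of $\Gamma/\cQ$, put $\cT_c=\gamma\cT_i$.
Every edge of $\cT$ lies in $\cT_c$ for exactly one $c\in\Gamma/Q_1$,
for exactly one $c\in\Gamma/Q_2$, and for no other $c$.

The edges of $\cT_1$ and $\cT_2$ at $v$ are as follows:
$$
\begin{array}{c|c|c}
 & \mbox{leaving }v & \mbox{entering }v\\ \hline
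\cT_1 & P_1e & P_1a^{-1}e\\
\cT_2 & P_2x^{-1}e & P_2bx^{-1}e=P_2a^{-1}e
\end{array}
$$
We have $P_1\cap P_2x^{-1}=\emptyset$, because $x\notin P_1P_2$. Also $P_1\cap P_2=1$.
So $a^{-1}e$ is the only common edge of $\cT_1$ and $\cT_2$ at $v$, and $v$ is its terminal vertex.
By transitivity on edges, for any $c\ne c'$ the terminal vertex of each edge of $\cT_c\cap\cT_{c'}$
has valence one in $\cT_c\cap\cT_{c'}$. This intersection is connected.
Hence it is empty, or a single vertex, or a union of edges with a common initial vertex.

Let $\gamma\in\Gamma$ fix two points $c\ne c'$. If $\cT_c$ and $\cT_{c'}$ are disjoint,
then $\gamma$ fixes the shortest path between them. This path contains an edge, so $\gamma=1$.
Otherwise, by the previous paragraph, $\gamma$ fixes a common vertex of the two trees.
After a translation we may assume that this vertex is $v$. Then $\gamma\in G$, and
$c=gQ_i$, $c'=g'Q_j$ for some $g,g'\in G$. Since $Q_i\cap G=P_i$ and $Q_j\cap G=P_j$,
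the element $\gamma$ fixes the distinct points $gP_i$ and $g'P_j$ of $G/\cP$. Therefore $\gamma=1$.

{\sc Remark}.
One can repeat \eqref{eq:letter} countably many times, so that every element that appears is eventually treated.
By Lemma 1, the union has an exact factorization. It is the universal envelope of $(G,P_1,P_2)$
among groups with a splitting RB-operator, since a morphism must send each letter $a$ to the first component of the image of $x$.
Its factors are free products of $P_1$ and $P_2$ with free groups.
The next two lemmas let us remove each letter right after it is adjoined.

{\bf Lemma 2}.
If $(G,\cP)$ is good, then $(\Gamma,\cQ)$ is good.

{\sc Proof}.
By H1, $\Gamma$ is hyperbolic relative to $\cP$.
Let $X$ be a finite relative generating set of $G$, and take $X\cup\{a\}$ for $\Gamma$.
Each generator lies in one of the free factors $G$ and $\langle a\rangle$.
So a geodesic word for an element is a concatenation of geodesic words for the syllables of its normal form.
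The syllables of an element of $Q_1$ are powers of $a$ and elements of $P_1$, and the latter have length one.
Hence all vertices of a geodesic with ends in $Q_1$ lie in $Q_1$, and $Q_1$ is relatively quasiconvex.
The same argument with $X\cup\{b\}$ applies to $Q_2$. The subgroups $Q_i$, $i\ge3$, have diameter one.
It remains to apply Lemma 1 and Theorem 1a.

{\bf Lemma 3}.
Let $(G,\cP)$ be good, and let $P_1,P_2$ be MIF groups. For any $x\in G$ and any finite $S\subset G$,
there is an epimorphism $\eta\colon G\to\bar G$ such that

a) $\eta$ is injective on $S$ and on each $P_i$, and $\eta(x)\in\eta(P_1)\eta(P_2)$;

b) the pair $(\bar G,\eta(\cP))$ is good;

c) $\ker\eta$ is torsion-free, every subgroup of prime order in $\bar G$ is the image of a subgroup of prime order in $G$, and
\begin{equation}\label{eq:norm}
N_{\bar G}(\eta(F))=\eta(N_G(F))\quad\mbox{for every }F\le G\mbox{ of prime order}.
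\end{equation}

{\sc Proof}.
If $x\in P_1P_2$, take the identity map. Otherwise form $(\Gamma,\cQ)$ by \eqref{eq:letter}.
By Lemma 2, we may apply Theorem 2 to $\Gamma$, $\cQ$, and $S$. Let $\Phi$ be the resulting finite set.
Since $P_1$ and $P_2$ are MIF groups, there are $a_0\in P_1$ and $b_0\in P_2$ such that the kernels $N_1,N_2$ of the retractions
$$
Q_1\to P_1,\quad a\mapsto a_0,\qquad\quad Q_2\to P_2,\quad b\mapsto b_0,
$$
do not meet $\Phi$. Put $N_i=1$ for $i\ge3$. Let $K$ be as in Theorem 2, let $\bar G=\Gamma/K$,
and let $\eta$ be the restriction to $G$ of the quotient map.
It is surjective, since $a$ and $a_0$ have the same image.

a) By Theorem 2, $\eta$ is injective on $S$ and maps $P_i$ isomorphically onto $\bar Q_i$.
From $x=ab$ we get $\eta(x)=\eta(a_0)\eta(b_0)$.

Before proving b) and c), we describe $K$. As $Q_1=P_1*\langle aa_0^{-1}\rangle$,
the group $N_1$ is free on the elements $g(aa_0^{-1})g^{-1}$, $g\in P_1$.
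Hence $N_1^{\ab}\cong\Z\bar Q_1$, and the same holds for $N_2$.
By Theorem 2c and \eqref{eq:relmod}, the group $K$ is free and $K^{\ab}\cong\Z\bar G\oplus\Z\bar G$.
So the Statement applies, with $\bar G$ acting freely on $\Omega$.

b) The group $\bar G$ is hyperbolic relative to $\eta(\cP)$ by Theorem 2a.
Suppose that two distinct points of $\bar G/\eta(\cP)$ have a nontrivial common stabilizer.
It is finite by H2, so it contains a subgroup $F$ of prime order.
Choose preimages $\gamma Q_i$ and $\gamma'Q_j$ of the two points in $\Gamma/\cQ$.
The groups $\gamma P_i\gamma^{-1}$ and $\gamma'P_j\gamma'^{-1}$ map isomorphically onto the stabilizers of these points.
So they contain lifts $F_1$ and $F_2$ of $F$, respectively.
By part a) of the Statement, $F_1=kF_2k^{-1}$ for some $k\in K$.
Thus $F_1$ fixes both $\gamma Q_i$ and $k\gamma'Q_j$.
These points are distinct, because their images are. This contradicts Lemma 1.

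c) The kernel of $\eta$ lies in the free group $K$.
A subgroup of prime order in $\bar G$ has no fixed points in $\Omega$, so it has a lift by part b) of the Statement.
This lift is conjugate in $\Gamma=G*\langle a\rangle$ to a subgroup of $G$.
As $\eta$ is surjective, there is a lift inside $G$.
Finally, $N_\Gamma(F)=N_G(F)$ for every nontrivial $F\le G$, so \eqref{eq:norm} follows from part a) of the Statement.

{\sc Proof of Theorem 4}.
Replacing $H$ by $H\times\Z$, we may assume that $H$ is infinite.
By H1, the group $G_0=A_1*\ldots*A_m*H$ and the family of its free factors form a good pair.
Enumerate all triples $(x,i,j)$ with $x\in G_0$ and $1\le i,j\le m$, $i\ne j$.

We construct epimorphisms $G_0\to G_1\to G_2\to\ldots$ such that $A_1,\ldots,A_m,H$ embed into every $G_n$
and form a good pair with it. If $(x,i,j)$ is the $n$th triple, we obtain $G_n$ by applying Lemma 3 to $G_{n-1}$,
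with the image of $x$ and with $A_i,A_j$ in the roles of $P_1,P_2$.

Let $G$ be the direct limit. Any equality in $G$ between elements of $G_0$ already holds in some $G_n$.
Hence $A_1,\ldots,A_m,H$ embed into $G$. Likewise, a nontrivial element fixing two distinct cosets in $G$
would do so in some $G_n$, so the family stays malnormal.
By construction, every element of $G$ lies in $A_iA_j$ for all $i\ne j$. The theorem is proved.

{\bf Example 2}.
By Theorems 3a and 4, every countable group embeds into an exact product of two free groups of rank 2.
There are continuum many finitely generated groups up to isomorphism, and a countable group contains only countably many.
So there are continuum many such products, and all but countably many of them are not finitely presented.

\section{Factors with the maximal and the minimal condition}

In this section, we find MIF groups that satisfy both chain conditions.
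The Tarski monsters of prime exponent do not suit this purpose, as they satisfy a law.
Fix an odd prime $p$.

{\bf Theorem 5}.
There is a two-generated simple MIF $p$-group all of whose proper subgroups are finite cyclic.

{\sc Definition}.
A noncyclic hyperbolic group is {\it admissible} if the normalizer of each subgroup of prime order
is a finite cyclic $p$-group. A {\it move} is an epimorphism $\eta\colon G\to\bar G$ of admissible groups
that has torsion-free kernel and satisfies \eqref{eq:norm}.

{\bf Lemma 4}.
In an admissible group $G$, each nontrivial finite subgroup is a cyclic $p$-group with finite normalizer,
and each elementary subgroup is cyclic. In particular, $G$ is a nonabelian MIF group.

{\sc Proof}.
A subgroup of prime order lies in its normalizer, so its order is $p$.
Thus a nontrivial finite subgroup $M$ is a $p$-group. It normalizes a subgroup of order $p$ in its center,
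so $M$ is cyclic. That subgroup is characteristic in $M$, hence $N_G(M)$ is finite.

An infinite elementary subgroup has a finite normal subgroup with infinite cyclic or infinite dihedral quotient.
This normal subgroup is trivial by the above, and $G$ has no involutions. So the elementary subgroup is cyclic.
It follows that $G$ is nonelementary and has no nontrivial finite normal subgroups, and Theorem 3a applies.

{\bf Lemma 5}.
Let $G$ be admissible, let $S\subset G$ be finite, and let $x\in G$.

a) There is a move $\eta$, injective on $S$, such that $\eta(x)$ has finite order.

b) For each finitely generated noncyclic $H\le G$, there is a move $\eta$, injective on $S$, such that $\eta(x)\in\eta(H)$.

{\sc Proof}.
Add the identity and a nontrivial commutator to $S$. Then any quotient that is injective on $S$ is noncyclic.

a) If $x$ has finite order, take the identity map. Otherwise, by Lemma 4,
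the maximal elementary subgroup containing $x$ is an infinite cyclic group $E=\langle h\rangle$.
By Theorem 1b, $G$ is hyperbolic relative to $E$.
For large $n$, Theorem 2 applies to $N=\langle h^{p^n}\rangle$.
We get a quotient $\bar G=G/K$, injective on $S$, in which the image $\bar E$ of $E$ is cyclic of order $p^n$.
It is hyperbolic by H3. The group $K$ is free, and by \eqref{eq:relmod}
the Statement applies with $\Omega=\bar G/\bar E$. Its part a) gives \eqref{eq:norm}.

Let $F\le\bar G$ have prime order. If $F$ has a lift, then $N_{\bar G}(F)$ is an image of a finite cyclic $p$-group.
If not, then $F$ fixes a unique point of $\Omega$. Its normalizer fixes the same point, so it lies in a conjugate of $\bar E$.
Hence $\bar G$ is admissible.

b) By Lemma 4, $H$ is nonelementary and normalizes no nontrivial finite subgroup.
By Theorem 3b, it contains a free subgroup of rank 4 that is quasiconvex and malnormal in $G$.
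Write this subgroup as $P_1*P_2$ with $P_1,P_2$ of rank 2.
Then $(P_1,P_2)$ is a malnormal family of quasiconvex MIF subgroups of $G$.
It forms a good pair with $G$ by Theorem 1b.
Lemma 3 gives $\eta\colon G\to\bar G$, injective on $S$, with $\eta(x)\in\eta(P_1)\eta(P_2)\subset\eta(H)$.
The group $\bar G$ is hyperbolic by H3. By Lemma 3c, it is admissible and $\eta$ is a move.

{\sc Proof of Theorem 5}.
Let $G_0$ be the free group on $u,v$, which is admissible, and let $S_0=\{[u,v]\}$.
We construct moves $G_0\to G_1\to\ldots$ and finite sets $S_n\subset G_n\setminus\{1\}$
such that $S_{n+1}$ contains the image of $S_n$. Elements of $G_0$ keep their names in $G_n$.
Enumerate the countably many tasks listed below. The $n$th task is performed on $G_n$
by a move that is injective on $S_n\cup\{1\}$. If no change is required, this move is the identity.

1) For each $x\in G_0$: make the order of $x$ finite, by Lemma 5a.

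2) For each finite $Y\subset G_0$ and each $x\in\{u,v\}$: if $\langle Y\rangle$ is noncyclic in $G_n$,
put $x$ into $\langle Y\rangle$, by Lemma 5b.

3) For each finite $W\subset G_0*\langle t\rangle$: if all elements of $W$ are nontrivial in $G_n*\langle t\rangle$,
choose $g\in G_n$ with $w(g)\ne1$ for all $w\in W$, by Lemma 4, and include these values in $S_{n+1}$.

Let $A$ be the direct limit. It is generated by $u,v$, and the elements of all sets $S_n$ are nontrivial in $A$.
By 1) and Lemma 4, $A$ is a $p$-group.
A finite set of nontrivial elements of $A*\langle t\rangle$ is the image of a set $W$ whose elements
are nontrivial at every stage. So $A$ is a MIF group by 3). In particular, it is infinite.
A finitely generated noncyclic subgroup of $A$ is the image of a subgroup $\langle Y\rangle$ that is noncyclic at every stage.
By 2), it contains $u$ and $v$, so it equals $A$.

Let $F\le A$ have order $p$. It is the image of a subgroup $F_n$ of order $p$ in some $G_n$.
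An element that normalizes $F$ normalizes the image of $F_n$ in some later $G_k$.
By \eqref{eq:norm}, $N_A(F)$ is therefore the image of $N_{G_n}(F_n)$, so it is finite cyclic.

Now let $1\ne M<A$ be a proper subgroup. All its finitely generated subgroups are cyclic, so $M$ is abelian.
Choose $F\le M$ of order $p$. Then $M\le N_A(F)$, and $M$ is finite cyclic.
If $M$ were normal in $A$, then so would be $F$, and $A=N_A(F)$ would be finite.
Hence $A$ is simple. The theorem is proved.

{\bf Corollary 1}.
Let $p\ne q$ be odd primes, and let $A$ and $B$ be a $p$-group and a $q$-group given by Theorem 5.
Every countable group $H$ embeds into a simple group $G$ with an exact factorization $G=AB$.

{\sc Proof}.
Take $G$ from Theorem 4. Let $N\trianglelefteq G$ contain an element $ab\ne1$, where $a\in A$, $b\in B$.
In $G/N$, the images of $a$ and $b^{-1}$ coincide. Their order is a power of both $p$ and $q$, so $a,b\in N$.
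By symmetry we may assume $a\ne1$. As $A$ is simple, $A\le N$, and so $N=A(N\cap B)$.
The proper malnormal subgroup $A$ is not normal, hence $N\cap B\ne1$. As $B$ is simple, $N=G$.

{\bf Corollary 2}.
Problems 1 and 2 have negative answers. Moreover, there is a simple group $G=AB$ in which $A$ and $B$ are
Noetherian, Artinian, periodic, and of Pr\"ufer rank 2, while $G$ is neither Noetherian nor Artinian
nor periodic, and has infinite Pr\"ufer rank.

{\sc Proof}.
Every subgroup of $A$ or $B$ is generated by two elements, and every proper one is finite.
This gives the stated properties of the factors.
Apply Corollary 1 to a free abelian group $H$ of countably infinite rank.

Theorem 4 with $m=3$ shows in the same way that the answers stay negative for triple factorizations $G=AB=AC=BC$.
Finally, Corollary 1 and Example 1 give

{\bf Corollary 3}.
Every countable group embeds into a simple group $G$ with a splitting RB-operator
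for which the group $(G,\circ)$ is both Noetherian and Artinian.

\end{document}
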